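\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=magenta,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\CL}{CL}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Lev}{\mathcal L}
\newcommand{\wt}{\widetilde}
\newcommand{\step}[1]{\par\medskip\noindent\textit{Step #1.}\ }

\begin{document}

\title{The Serre and Levi problems up to one eigenvalue}
\author{Claude}
\date{Autonomous unpublished manuscript}

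\begin{abstract}
A complex space which is locally Stein over a Stein base need not be Stein. This is shown by the counterexamples of Skoda and of C\oe ur\'e--Loeb to the Serre problem, of Forn\ae ss to the Levi problem for ramified Riemann domains, and of Kusakabe--Ohsawa to the Levi problem on singular Stein spaces. We prove that such a space is always $2$-complete: whatever its dimension, it has a smooth exhaustion function whose Levi form has at most one nonpositive eigenvalue. More generally, the source of a locally $r$-complete map with Stein fibers into a $q$-complete space is $(q+r)$-complete, and this bound is attained for all $q$ and $r$. In particular, a locally $r$-complete open subset of a Stein space is $(r+1)$-complete.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A holomorphic map $\pi\colon X\to Y$ is locally Stein if every point of $Y$ has a neighborhood with Stein preimage. Three classical problems ask whether $X$ is then Stein as soon as $Y$ is. In the Serre problem \cite{serre}, $\pi$ is a locally trivial fibration. In the Levi problem for ramified Riemann domains, $\pi$ has discrete fibers. In the Levi problem on singular spaces, $\pi$ is the inclusion of an open subset. All three have negative answers. The first was settled by Skoda \cite{skoda}, and with a bounded domain as fiber by C\oe ur\'e and Loeb \cite{coeure_loeb}; the second by Forn\ae ss \cite{fornaess}. Recently, Preda \cite{preda} realized the C\oe ur\'e--Loeb manifold $E_{\CL}$ as an open subset of a Stein space, and Kusakabe and Ohsawa \cite{kusakabe_ohsawa} used a related construction to settle the third.

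This leaves the question of how much convexity does pass from local to global. The natural scale is that of Andreotti and Grauert \cite{andreotti_grauert}. A space is $q$-complete if it has a smooth exhaustion function whose Levi form has at most $q-1$ nonpositive eigenvalues, and the $1$-complete spaces are the Stein spaces. Jennane \cite{jennane79,jennane81} proved that if $\pi$ is locally Stein and $Y$ is Stein, then the coherent cohomology of $X$ vanishes in degrees at least $2$. This suggests that $X$ is $2$-complete, but it does not produce an exhaustion function. As Col\c toiu explains in \cite[Section 6]{coltoiu_survey}, the patching methods for locally Stein open sets give only $2$-completeness with corners. Smoothing the corners by the theorem of Diederich and Forn\ae ss \cite{diederich_fornaess} gives, on a manifold of dimension $n$, only $(n-\lfloor n/2\rfloor+1)$-completeness.

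We prove that $X$ is always $2$-complete. No restriction is placed on the dimensions, the singularities, the fibers or the structure group. Thus, in each of the three problems, at most one eigenvalue of the Levi form is lost, and by the counterexamples above this is the best possible statement. The proof also applies when the base is $q$-complete and the map is locally $r$-complete with Stein fibers, and it gives the optimal bound $q+r$. As a special case, a locally $r$-complete open subset of a Stein space is $(r+1)$-complete. To our knowledge, this is new even in $\C^n$.

\medskip

Section \ref{sec:prelim} fixes the definitions and records two elementary constructions. In Section \ref{sec:main} we prove a general patching theorem in five steps, apply it to the problems above, and show that the bounds are sharp. We close with a remark on two questions that the method leaves open.

\section{Preliminaries}\label{sec:prelim}

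Complex spaces are reduced and have countable topology. A \emph{chart} of $X$ is an open set $U\subset X$ embedded as a closed analytic subset of an open set $\wt U\subset\C^M$. A function on $X$ is \emph{smooth} if it locally extends to a $C^\infty$ function on such a set $\wt U$; extensions are marked by a tilde. An \emph{exhaustion function} is a real function whose sublevel sets $\{f\le c\}$ are compact. After adding a constant, we always take smooth exhaustion functions to be nonnegative.

\subsection{\texorpdfstring{$q$}{q}-convex functions}

For a smooth real function $f$ on an open subset of $\C^M$ and $v\in\C^M$, we write
\[
\partial f(v)=\sum_i\frac{\partial f}{\partial z_i}v_i,
\qquad
\Lev f(v)=\sum_{i,j}\frac{\partial^2f}{\partial z_i\partial\bar z_j}v_i\bar v_j ,
\]
leaving the base point implicit. If $g$ is another such function, $\lambda$ is a function of one real variable and $p$ is a holomorphic map, then
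\begin{equation}\label{eq:rules}
\begin{aligned}
\Lev(fg)(v)&=f\,\Lev g(v)+g\,\Lev f(v)+2\operatorname{Re}\bigl(\partial f(v)\overline{\partial g(v)}\bigr),\\
\Lev(\lambda\circ f)(v)&=\lambda'(f)\,\Lev f(v)+\lambda''(f)\,|\partial f(v)|^2,\\
\Lev(f\circ p)(v)&=\Lev f\bigl(dp(v)\bigr).
\end{aligned}
\end{equation}

A smooth real function $f$ on $X$ is \emph{$q$-convex} if, near every $x\in X$, it has an extension to some chart whose Levi form at $x$ is positive definite on a complex subspace of codimension at most $q-1$. The extension then has this property at all nearby points. The $1$-convex functions are the strictly plurisubharmonic ones.

A $q$-convex function has a $q$-convex extension to \emph{every} chart at $x$, once the chart is shrunk. Indeed, near $x$ every chart factors through a submanifold whose dimension is the embedding dimension of $X$ at $x$, and two such minimal charts differ by a biholomorphism. Restriction to a submanifold preserves $q$-convexity, and a $q$-convex function $f(z)$ on $\{w=0\}$ has the $q$-convex extension $f(z)+|w|^2$.

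The space $X$ is \emph{$q$-complete} if it has a $q$-convex exhaustion function; the empty space is allowed. It is $1$-complete if and only if it is Stein \cite{narasimhan}. If it is $q$-complete, then $H^i(X,\mathcal F)=0$ for all $i\ge q$ and all coherent sheaves $\mathcal F$ \cite{andreotti_grauert}. A holomorphic map $\pi\colon X\to Y$ is \emph{locally $r$-complete} if every point of $Y$ has an open neighborhood with $r$-complete preimage. An open subset is called locally $r$-complete if its inclusion map is.

\subsection{Convex reparametrizations and step functions}

\begin{lemma}\label{lem:growth}
Let $f\ge0$ be a smooth exhaustion function on $X$, let $(U_\alpha)$ be a locally finite family of relatively compact subsets, and let $C_\alpha$ be constants. There is a smooth function $h$ on $\R$ such that $h(t)\ge t$, $h'(t)>0$ and $h''(t)>0$ for $t\ge0$, and such that $h'\ge C_\alpha$ and $h''\ge C_\alpha$ on $f(U_\alpha)$ for every $\alpha$.
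\end{lemma}

\begin{proof}
Each sublevel set of $f$ meets only finitely many $U_\alpha$. Hence there is a smooth nondecreasing function $g\ge1$ on $\R$ with $g\ge C_\alpha$ on $f(U_\alpha)$. Define $h$ by $h(0)=0$ and $h'(t)=\int_0^{t+1}g$.
\end{proof}

Let $G\subset X$ be an $r$-complete open set with $r$-convex exhaustion function $\varphi$. Let $\lambda\colon\R\to[0,1]$ be smooth and nondecreasing, equal to $0$ on $(-\infty,c]$ and to $1$ on $[c+1,\infty)$. We call
\[
\beta=\lambda\circ\varphi\ \text{ on }G,\qquad \beta=1\ \text{ on }X\setminus G
\]
an \emph{$r$-step function}. It is smooth on $X$, because $\supp(1-\beta)$ lies in the compact set $\{\varphi\le c+1\}\subset G$. By taking $c$ large, we can make $\beta$ vanish on a neighborhood of any given compact subset of $G$.

\section{The main result}\label{sec:main}

The usual way to patch local exhaustion functions is to reparametrize them so that their differences are bounded over compact subsets of the base. The errors caused by cutting them off are then absorbed by a sufficiently convex function from the base. Under a hyperconvexity assumption this can be done with convex reparametrizations, and it proves that the total space is Stein; see Stehl\'e \cite{stehle} and Col\c toiu--Mihalache \cite{coltoiu_mihalache}.

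In general, nonconvex reparametrizations are needed. Col\c toiu \cite[Section 6]{coltoiu_survey} points out that each local function then loses one positive eigenvalue, and that patching leads only to functions with corners. The obstacle is that different functions lose different directions. When there is no base this obstacle is absent, and Col\c toiu \cite{coltoiu_unions} proved that an increasing union of Stein open sets is $2$-complete.

Our proof follows the same scheme of bounded differences. The new point is to replace the local exhaustion functions by \emph{interlaced} sums of step functions. Near any given point, all of the sums but one are then constant. The remaining one alone contributes to the loss, however many sets of the cover overlap there.

For locally $r$-complete maps into $q$-complete spaces, the vanishing of coherent cohomology in degrees at least $q+r$ is due to V\^aj\^aitu \cite{vajaitu94}. The following theorem gives the exhaustion function itself, under a condition on the fibers which is automatic for $r=1$.

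\begin{theorem}\label{thm:patching}
Let $\pi\colon X\to Y$ be a holomorphic map of complex spaces, and let $q,r\ge1$. Assume that $Y$ is $q$-complete and that:
\begin{enumerate}[\rm(i)]
\item every point of $Y$ has an open neighborhood $W$ such that each compact subset of $\pi^{-1}(W)$ is contained in an $r$-complete open subset of $X$;
\item each compact subset of a fiber of $\pi$ has an open neighborhood in $X$ which carries a smooth strictly plurisubharmonic function.
\end{enumerate}
Then $X$ is $(q+r)$-complete.
\end{theorem}

\begin{proof}
Let $\rho\ge0$ be a $q$-convex exhaustion function on $Y$. Choose a smooth partition of unity $(\theta_k)_{k\ge1}$ on $Y$, with locally finite supports, and compact sets $S_k\subset Y$ such that $\supp\theta_k\subset\operatorname{int}S_k$ and each $S_k$ lies in a set $W$ as in (i). Put $X_k=\pi^{-1}(S_k)$. Choose compact sets $K_m\subset\operatorname{int}K_{m+1}$, $m\ge1$, whose union is $X$.

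\step{1} We construct the interlaced step functions. Order the pairs of integers $(m,k)$ with $1\le k\le m$ lexicographically:
\[
(1,1)<(2,1)<(2,2)<(3,1)<(3,2)<(3,3)<\cdots .
\]
Suppose that $r$-step functions $\beta_{m',k'}$ have been chosen for all $(m',k')<(m,k)$. The set
\[
L_{m,k}=X_k\cap\Bigl(K_m\cup\bigcup_{(m',k')<(m,k)}\supp(1-\beta_{m',k'})\Bigr)
\]
is compact. By (i), it lies in an $r$-complete open subset of $X$. We may therefore choose an $r$-step function $\beta_{m,k}$ which vanishes on a neighborhood of $L_{m,k}$.

The functions obtained in this way have two properties. First,
\begin{equation}\label{eq:monotone}
\beta_{m',k'}\ge\beta_{m,k}\quad\text{on }X_k\qquad\text{whenever }(m',k')<(m,k).
\end{equation}
Indeed, at a point of $X_k$ either $\beta_{m',k'}=1$, or the point belongs to $L_{m,k}$ and $\beta_{m,k}=0$. Second, the compact sets
\[
T_{m,k}=X_k\cap\supp\beta_{m,k}\cap\supp(1-\beta_{m,k})
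\]
are pairwise disjoint. Indeed, if $(m',k')<(m,k)$, a common point of $T_{m',k'}$ and $T_{m,k}$ would belong to $L_{m,k}$, which does not meet $\supp\beta_{m,k}$. Note that near a point of $X_k\setminus T_{m,k}$ the function $\beta_{m,k}$ is constant, equal to $0$ or to $1$.

\step{2} We add up the steps and compare the sums. Define
\[
u_k=\sum_{m\ge k}\beta_{m,k}\quad\text{on }X_k .
\]
Since $\beta_{m,k}=0$ on $X_k\cap K_m$, the sum is locally finite, and $u_k$ is smooth on $\pi^{-1}(\operatorname{int}S_k)$. Each $\beta_{m,k}$ equals $1$ outside a compact set, so the sublevel sets of $u_k$ in $X_k$ are compact.

Let $k<l$. On $X_k\cap X_l$, inequality \eqref{eq:monotone} gives $\beta_{m+1,k}\le\beta_{m,l}\le\beta_{m,k}$ for all $m\ge l$. Summing over $m\ge l$, and bounding each of $\beta_{k,k},\dots,\beta_{l,k}$ by $1$, we get $u_l\le u_k\le u_l+(l-k+1)$. Hence, for all $k$ and $l$,
\begin{equation}\label{eq:bounded}
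|u_k-u_l|\le|k-l|+1\quad\text{on }X_k\cap X_l .
\end{equation}

Now put
\[
u=\sum_k(\theta_k\circ\pi)\,u_k ,
\]
where each term is extended by $0$. This is a smooth nonnegative function on $X$. At every point it is a convex combination of some of the values $u_k$, and over a compact subset $S\subset Y$ only finitely many indices occur. So $\{u\le c\}\cap\pi^{-1}(S)$ is a closed subset of a finite union of sublevel sets of the $u_k$, and it is compact.

\step{3} We add a function from the base and obtain a weak form of $(q+r)$-convexity. Given $y_0\in Y$, let $I$ be the finite set of those $k$ with $y_0\in\supp\theta_k$. Choose a chart $V\subset\wt V\subset\C^N$ around $y_0$ so small that:
\begin{itemize}
\item $V\subset S_k$ for $k\in I$, and $\theta_k=0$ on $V$ for $k\notin I$;
\item $\rho$ has a $q$-convex extension $\wt\rho$ to $\wt V$;
\item the functions $\theta_k$, $k\in I$, have smooth extensions $\wt\theta_k$ to $\wt V$ with $\sum_{k\in I}\wt\theta_k=1$.
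\end{itemize}
The last condition is achieved by dividing arbitrary extensions by their sum. Cover $Y$ by a locally finite family of open sets $V'_\alpha$, each relatively compact in a chart $V_\alpha\subset\wt V_\alpha$ of this kind, with index set $I_\alpha$. The extensions are fixed once and for all on each of these charts.

By compactness, there is $\varepsilon_\alpha>0$ such that every $y\in V'_\alpha$ has a subspace $M_y$ of codimension at most $q-1$ on which $\Lev\wt\rho(w)\ge\varepsilon_\alpha|w|^2$. Since $\sum_{k\in I_\alpha}\Lev\wt\theta_k=0$, a sum $\sum c_k\Lev\wt\theta_k$ depends only on the differences of the numbers $c_k$. So there is a constant $C_\alpha$ such that
\[
\Bigl|\sum_{k\in I_\alpha}c_k\,\Lev\wt\theta_k(w)\Bigr|\le C_\alpha|w|^2\quad\text{on }V'_\alpha
\]
for all real numbers $c_k$ satisfying $|c_k-c_l|\le|k-l|+1$. By Lemma \ref{lem:growth}, we can choose $\chi$, convex and increasing with $\chi(t)\ge t$ on $[0,\infty)$, such that $\chi'\ge(C_\alpha+1)/\varepsilon_\alpha$ on $\rho(V'_\alpha)$. For all such numbers $c_k$, we then have
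\begin{equation}\label{eq:base}
\Lev(\chi\circ\wt\rho)(w)+\sum_{k\in I_\alpha}c_k\,\Lev\wt\theta_k(w)\ge|w|^2
\qquad\text{at }y\in V'_\alpha,\text{ for }w\in M_y .
\end{equation}

Define
\[
f=\chi\circ\rho\circ\pi+u .
\]
By Step 2, $f$ is a nonnegative smooth exhaustion function on $X$. We claim that every $x_0\in X$ lies in a chart $U\subset\wt U\subset\C^M$, with a holomorphic extension $\wt\pi\colon\wt U\to\wt V_\alpha$ of $\pi$ and a smooth extension $\wt f$ of $f$, such that the following holds. For each $x\in U$ there is a subspace $H_x\subset\C^M$ of codimension at most $q+r-1$ with
\begin{equation}\label{eq:weak}
\Lev\wt f(v)\ge|d\wt\pi(v)|^2\qquad\text{at }x,\text{ for }v\in H_x .
\end{equation}

To prove this, choose $\alpha$ with $\pi(x_0)\in V'_\alpha$, and choose a chart with $\pi(U)\subset V'_\alpha$ on which $\pi$ extends. Then $U\subset X_k$ for all $k\in I_\alpha$. Near $x_0$, only finitely many of the functions $\beta_{m,k}$ with $k\in I_\alpha$ are not identically zero. By Step 1, the point $x_0$ belongs to at most one of the corresponding sets $T_{m,k}$. After shrinking $U$, there are therefore constants $a_k$ and an index $l\in I_\alpha$ such that
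\[
u_k=a_k\quad(k\in I_\alpha,\ k\ne l),\qquad u_l=a_l+\lambda\circ\varphi\qquad\text{on }U,
\]
where $\varphi$ is $r$-convex and $\lambda$ is nondecreasing. If all the $u_k$ are constant near $x_0$, we take $\lambda=0$ and $\varphi=|z|^2$. Shrinking again, we take an $r$-convex extension $\wt\varphi$ of $\varphi$ to $\wt U$ and set
\[
\wt f=\Bigl(\chi\circ\wt\rho+\sum_{k\in I_\alpha}a_k\wt\theta_k\Bigr)\circ\wt\pi
+(\wt\theta_l\circ\wt\pi)\cdot(\lambda\circ\wt\varphi).
\]

For $x\in U$, let $N_x\subset\C^M$ be a subspace of codimension at most $r-1$ on which $\Lev\wt\varphi$ is positive at $x$. Let
\[
H_x=\bigl\{v\in N_x:\ \partial\wt\varphi(v)=0,\ \ d\wt\pi(v)\in M_{\pi(x)}\bigr\},
\]
the differentials being taken at $x$. Its codimension is at most $(r-1)+1+(q-1)=q+r-1$. Let $v\in H_x$ and $w=d\wt\pi(v)$. When $\Lev\wt f(v)$ is expanded by \eqref{eq:rules}, the term containing $\lambda''$ and the mixed term both vanish, because $\partial\wt\varphi(v)=0$. What remains is
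\[
\Lev\wt f(v)=\Lev(\chi\circ\wt\rho)(w)+\sum_{k\in I_\alpha}u_k(x)\,\Lev\wt\theta_k(w)
+\theta_l(\pi(x))\,\lambda'(\varphi(x))\,\Lev\wt\varphi(v).
\]
The last term is nonnegative. By \eqref{eq:bounded}, we may apply \eqref{eq:base} with $c_k=u_k(x)$ to the other terms. This proves \eqref{eq:weak}.

\step{4} We construct a function which supplies positivity along the fibers. The map
\[
P=(\pi,f)\colon X\longrightarrow Y\times\R
\]
is proper, because $f$ is an exhaustion function. Each fiber of $P$ is a compact subset of a fiber of $\pi$. By (ii) and properness, every point of $Y\times\R$ thus has an open neighborhood $O$ such that $P^{-1}(O)$ carries a smooth strictly plurisubharmonic function. Taking its exponential, we may assume that this function is positive. Choose a locally finite smooth partition of unity $(\tau_j)$ on $Y\times\R$, with $\supp\tau_j$ contained in such a set $O_j$. Let $\psi_j>0$ be the corresponding function on $P^{-1}(O_j)$, and put
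\[
\psi=\sum_j(\tau_j\circ P)\,\psi_j .
\]
This is a smooth nonnegative function on $X$.

Fix $x_0\in X$ and a chart as in Step 3. We shrink the chart as needed, which does not affect \eqref{eq:weak}. Near $x_0$, only the finitely many $j$ with $P(x_0)\in\supp\tau_j$ contribute to $\psi$. For these $j$, take a strictly plurisubharmonic extension $\wt\psi_j$ of $\psi_j$ to $\wt U$, and a smooth extension $\wt\tau_j$ of $\tau_j$ to a neighborhood of $P(x_0)$ in $\C^N\times\R$. Set
\[
t_j=\wt\tau_j\circ(\wt\pi,\wt f),\qquad
\wt\psi=\sum_jt_j\wt\psi_j,\qquad
B(v)=|d\wt\pi(v)|^2+|\partial\wt f(v)|^2 .
\]
Since $\wt\pi$ is holomorphic, the chain rule gives a constant $C$ such that, near $x_0$,
\[
|\partial t_j(v)|^2\le C\,B(v),\qquad
|\Lev t_j(v)|\le C\bigl(B(v)+|\Lev\wt f(v)|\bigr).
\]
At the points of $U$, the $t_j$ are nonnegative and have sum $1$. Hence $\sum_jt_j\Lev\wt\psi_j(v)\ge2\varepsilon|v|^2$ there, for some $\varepsilon>0$. In the product rule for $\Lev\wt\psi$, the mixed terms are bounded by a constant times $|v|\,B(v)^{1/2}$, hence by $\varepsilon|v|^2$ plus a constant times $B(v)$. So there is a constant $A$ such that
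\[
\Lev\wt\psi(v)\ge\varepsilon|v|^2-A\bigl(B(v)+|\Lev\wt f(v)|\bigr)
\]
at every $x\in U$ and for every $v\in\C^M$. If $v\in H_x$, then \eqref{eq:weak} shows that $\Lev\wt f(v)\ge0$ and that $B(v)\le\Lev\wt f(v)+|\partial\wt f(v)|^2$. Therefore
\begin{equation}\label{eq:vertical}
\Lev\wt\psi(v)\ge\varepsilon|v|^2-2A\,\Lev\wt f(v)-A\,|\partial\wt f(v)|^2
\qquad\text{at }x\in U,\text{ for }v\in H_x .
\end{equation}

\step{5} We combine $f$ and $\psi$. Cover $X$ by a locally finite family of relatively compact open sets $U_\gamma$, each contained in a chart on which \eqref{eq:weak} and \eqref{eq:vertical} hold, with constants $\varepsilon_\gamma$ and $A_\gamma$. By Lemma \ref{lem:growth}, choose $h$ such that $h(t)\ge t$ for $t\ge0$, and $h',h''\ge2A_\gamma$ on $f(U_\gamma)$. Define
\[
\Phi=h\circ f+\psi .
\]
Since $\Phi\ge f$, it is an exhaustion function. Let $x\in U_\gamma$ and $v\in H_x$. The extension $\wt\Phi=h\circ\wt f+\wt\psi$ satisfies, at $x$,
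\[
\Lev\wt\Phi(v)\ge\bigl(h'(f(x))-2A_\gamma\bigr)\Lev\wt f(v)
+\bigl(h''(f(x))-A_\gamma\bigr)|\partial\wt f(v)|^2+\varepsilon_\gamma|v|^2
\ge\varepsilon_\gamma|v|^2 .
\]
As $H_x$ has codimension at most $q+r-1$, the function $\Phi$ is $(q+r)$-convex.
\end{proof}

We now apply this to the problems discussed in the introduction.

\begin{theorem}\label{thm:main}
Let $\pi\colon X\to Y$ be a holomorphic map into a $q$-complete space.
\begin{enumerate}[\rm(a)]
\item If $\pi$ is locally Stein, then $X$ is $(q+1)$-complete.
\item If $\pi$ is locally $r$-complete and has Stein fibers, then $X$ is $(q+r)$-complete.
\end{enumerate}
In particular, the following spaces are $2$-complete: the total space of a locally trivial holomorphic fibration with Stein base and Stein fiber; a locally Stein Riemann domain over a Stein space, ramified or not; and a locally Stein open subset of a Stein space. Moreover, a locally $r$-complete open subset of a Stein space is $(r+1)$-complete.
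\end{theorem}

\begin{proof}
In both cases, condition (i) of Theorem \ref{thm:patching} holds with $\pi^{-1}(W)$ itself as the $r$-complete open set, where $r=1$ in case (a). In case (a), the Stein open sets $\pi^{-1}(W)$ carry strictly plurisubharmonic functions, which gives (ii). In case (b), condition (ii) follows from Siu's theorem \cite{siu} that a Stein closed analytic subset of a complex space has a Stein open neighborhood. The particular cases are obtained by taking $q=1$. For the last one, note that the fibers of an inclusion are points or empty.
\end{proof}

The manifold $E_{\CL}$ fibers over $\C^*$ and is the union of two Stein open sets, so its $2$-completeness also follows from the known results on finite unions \cite{vajaitu96}. The bound given by such arguments grows with the dimension of the base. Theorem \ref{thm:main} shows, for example, that the product of any number of copies of $E_{\CL}$ is still $2$-complete. Similarly, a locally $r$-complete open subset of $\C^n$ is $r$-complete with corners (see \cite{peternell}), and \cite{diederich_fornaess} turns this into $(n-\lfloor n/r\rfloor+1)$-completeness. Theorem \ref{thm:main} gives the bound $r+1$, which does not depend on $n$.

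Condition (i) of Theorem \ref{thm:patching} also allows increasing unions. Thus an open subset of a Stein space is $(r+1)$-complete as soon as it is locally an increasing union of $r$-complete open sets.

Results whose proofs use an exhaustion function, and not only the vanishing of cohomology, now become available. Here are two of them.

\begin{corollary}
Let $\pi\colon X\to Y$ be a holomorphic map into a Stein space, and let $n=\dim X<\infty$.
\begin{enumerate}[\rm(a)]
\item If $\pi$ is locally $r$-complete and has Stein fibers, then $X$ has the homotopy type of a CW complex of dimension at most $n+r$.
\item Suppose that $\pi$ is locally Stein, that $X$ is connected and normal, and that $n\ge3$. If $\Omega\subset X$ is a domain and $K\subset\Omega$ is compact with $\Omega\setminus K$ connected, then every meromorphic function on $\Omega\setminus K$ extends meromorphically to $\Omega$.
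\end{enumerate}
\end{corollary}

\begin{proof}
By Hamm's theorem \cite{hamm}, an $s$-complete space of dimension $n$ has the homotopy type of a CW complex of dimension at most $n+s-1$. Part (a) is the case $s=r+1$. Merker and Porten \cite{merker_porten} proved the extension property in (b) for all connected normal $(n-1)$-complete spaces of dimension $n$. Our space $X$ is $2$-complete and $2\le n-1$.
\end{proof}

Next, we show that none of the bounds in Theorem \ref{thm:main} can be lowered.

\begin{proposition}\label{prop:sharp}
Let $q,r\ge1$.
\begin{enumerate}[\rm(a)]
\item There is a locally $r$-complete map $\pi\colon X\to Y$ of complex manifolds, with Stein fibers, such that $Y$ is $q$-complete and $X$ is not $(q+r-1)$-complete.
\item There is a locally $r$-complete open subset of a normal Stein space which is not $r$-complete.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $p\colon E\to Z$ be a locally Stein map from a non-Stein manifold $E$ to a Stein space $Z$. Since $E$ is not Stein, Serre's criterion gives a coherent sheaf $\mathcal F$ with $H^1(E,\mathcal F)\ne0$. Consider the map
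\[
\pi\colon X=E\times\PP^{q-1}\times(\C^r\setminus\{0\})\longrightarrow Y=Z\times\PP^{q-1}\times\C^r
\]
induced by $p$. Its fibers are Stein. The pullback of a strictly plurisubharmonic exhaustion function of $Z\times\C^r$ is $q$-convex, so $Y$ is $q$-complete.

Let $D\subset\C^r$ be a ball centered at $0$. Then $D\setminus\{0\}$ is $r$-complete: add $-\log|\zeta|^2$, whose Levi form vanishes in the radial direction, to a strictly plurisubharmonic exhaustion function of $D$. The product of a Stein space and an $r$-complete space is $r$-complete. Hence $\pi$ is locally $r$-complete.

Put $Q=\PP^{q-1}\times\PP^{r-1}$ and $d=\dim Q=q+r-2$. Let $\mathcal G=\mathcal F\boxtimes K_Q$ on $E\times Q$, where $K_Q$ is the canonical sheaf. We have $H^d(Q,K_Q)=\C$, and the other cohomology groups of $K_Q$ vanish. The projection formula and the Leray spectral sequence therefore give
\[
H^{d+1}(E\times Q,\mathcal G)\cong H^1(E,\mathcal F)\ne0 .
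\]
The natural map $\sigma\colon X\to E\times Q$ is a principal $\C^*$-bundle. By Cartan's theorem B, the higher direct images of $\sigma^*\mathcal G$ vanish. Averaging over the unit circle in $\C^*$ shows that $\mathcal G$ is a direct summand of $\sigma_*\sigma^*\mathcal G$. Consequently $H^{q+r-1}(X,\sigma^*\mathcal G)\ne0$, and $X$ is not $(q+r-1)$-complete.

For (a), take for $p$ the C\oe ur\'e--Loeb fibration $E_{\CL}\to\C^*$. For (b), take $q=1$ and use the theorem of Kusakabe and Ohsawa \cite[Theorem 1.7]{kusakabe_ohsawa}. It provides a normal Stein space $Z$ and a locally Stein, non-Stein open subset $E\subset Z$ contained in the regular part. With $p$ the inclusion, $X$ is an open subset of $Y=Z\times\C^r$.
\end{proof}

\begin{remark}
Two questions are left open, both for $r\ge2$. The ambient space in Proposition \ref{prop:sharp}(b) is singular, and we do not know whether a locally $r$-complete open subset of a Stein \emph{manifold} is always $r$-complete. For $r=1$ it is, by the theorem of Docquier and Grauert \cite{docquier_grauert}, and Theorem \ref{thm:main} shows that in general the loss is at most one. We also do not know whether condition (ii) can be omitted from Theorem \ref{thm:patching}. It is used only in Step 4. Without it, Steps 1--3 still give a smooth exhaustion function whose Levi form has at most $q+r-1$ negative eigenvalues, but zero eigenvalues may occur along the fibers.
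\end{remark}

\end{document}
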